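\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\def\demo{\noindent{\bf Proof. }}
\def\CC{{\mathbb C}}
\def\pp{{\mathbb P}}
\def\AAA{{\mathbb A}}
\def\ft{{\mathfrak t}}
\def\Det{{\rm Det}}
\def\Sym{{\rm Sym}}
\def\Tor{{\rm Tor}}
\def\tr{{\rm tr}}
\def\Id{{\rm Id}}
\def\phi{\varphi}

\begin{document}

\begin{center}
{\Large\sc The determinantal structure of hypersurfaces\\[4pt] with a small dual variety}
\footnotetext{AMS Mathematics Subject Classification (2020). Primary 14M12, 14N05; Secondary 13C40, 14E05, 14J70, 17C40.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $f$ be an irreducible complex form of degree $d$, let $\rho$ be the rank of its Hessian matrix and let $k$ be the dimension of the dual variety of $V(f)$. It is shown that $dk\geq 2(\rho-2)$, unless $f$ arises by a linear substitution from the generic symmetric determinant, the generic determinant or the generic Pfaffian of degree $d$, or from the Cartan cubic. The bound is sharp. In particular, a $k$-dimensional variety in $\pp^N$ whose dual is a hypersurface with non-vanishing Hessian has codegree at least $2(N-1)/k$, unless it is a projection of a Scorza variety.
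\end{abstract}

\section*{Introduction}

Let $d\geq 3$ be an integer and let $\AAA$ be a complex composition algebra, of dimension $a\in\{1,2,4,8\}$, with $d=3$ if $a=8$. Consider the generic Hermitian matrix
\begin{equation}\label{hermitian}
\left(\begin{matrix}
z_1&z_{1,2}&\ldots&z_{1,d}\\
\overline{z_{1,2}}&z_2&\ldots&z_{2,d}\\
\vdots&\vdots&\ddots&\vdots\\
\overline{z_{1,d}}&\overline{z_{2,d}}&\ldots&z_d
\end{matrix}\right),\qquad z_i\in\CC,\quad z_{i,j}\in\AAA .
\end{equation}
According to the value of $a$, its determinant is the generic symmetric determinant, the generic determinant, the generic Pfaffian or the Cartan cubic. The dual variety of this hypersurface is a {\em Scorza variety}: $v_2(\pp^{d-1})$, $\pp^{d-1}\times\pp^{d-1}$, the Grassmannian $G(2,2d)$ or the Cayley plane. Its dimension $a(d-1)$ is very small compared with the number of variables.

This smallness persists under degeneration. Cunha, Ramos and Simis (\cite{CuRaSi1}, \cite{CuRaSi2}) identify entries of a generic or symmetric matrix, or set entries to zero, and compute the Hessian and the dual variety of the resulting determinant. For example, identifying two diagonal entries of the symmetric matrix (``cloning'') gives a homaloidal form $f$ whose dual variety still has dimension $d-1$, and whose Hessian is a power of $f$ times a quadric.

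The present paper goes in the opposite direction. One is given an irreducible form $f$ of degree $d$ in $n$ variables, and no matrix. One knows only the dimension $k$ of the dual variety and the rank $\rho$ of the Hessian matrix. The question is when these numbers force $f$ to be a degeneration of the determinant of (\ref{hermitian}).

The starting point is due to B.~Segre \cite{Segre}. The Hessian determinant is divisible by $f^{n-k-2}$, so if it does not vanish there is a residual factor, of degree
$$r=d(k+2)-2n\geq 0 .$$
The complete divisibility conjecture of Russo and Zak (\cite[Question 5.3.11]{Russo}, \cite[Conjecture 4.15]{Zak2}) predicts that $r=0$ only for quadrics and for the determinants of (\ref{hermitian}). Fu and Liu \cite{FuLiu} survey the cases on record, which rest on Zak's work on codegree three \cite{Zak1} and on the theory of curves and surfaces of small class, and they settle the case where the dual variety is a smooth threefold. Landsberg, Manivel and Ressayre \cite{LMR} show that the generic determinant is rigid among forms with $k\leq 2d-2$. For smooth varieties, projections of the Veronese variety have been characterized by their secant defect in \cite{MSS} and \cite{Han}.

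We prove that the determinantal description holds well beyond the extreme case, and find the exact point where it stops. Namely, for every irreducible form,
$$dk\ \geq\ 2(\rho-2),$$
unless $f$ is obtained from the determinant of (\ref{hermitian}) by a linear substitution whose image has codimension at most $d-3$. Nothing is assumed about the singularities of $V(f)$ or of its dual, and the Hessian determinant may vanish. When it does not vanish, the theorem describes all forms in the range $r<2d-4$. The first value $r=0$ is the subject of the conjecture above, and the cloned determinant has $r=2$. At $r=2d-4$ other forms appear.

The argument is modeled on Castelnuovo's lemma: an excess of relations among points in uniform position forces a determinantal structure. The contents are as follows.

Section~\ref{basic} fixes the notation and recalls the shape of $f$ along a fiber of the Gauss map.

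Section~\ref{line} studies the $d$ tangent spaces to the dual variety that correspond to the points of $V(f)$ on a general line. By the classical Reiss relation, the second fundamental forms of $V(f)$ at these points add up to zero. If $dk<2(\rho-2)$, this puts the line in a plane that cuts $V(f)$ in $d$ lines. Partial fractions on that plane split the tangent spaces into pieces $E_{i,j}$, which will be the entries of the matrix.

Section~\ref{rep} contains the main theorem. The pieces $E_{i,j}$ may satisfy linear relations, and the crucial step is to lift $f$ to a polynomial ring in which they are independent. This is done by a vanishing of Tor modules, which holds precisely in the range we need. The last step recovers the algebra $\AAA$ in the manner of Jacobson's coordinatization theorem \cite{Jacobson}. Composition formulas were extracted from second fundamental forms before, notably by Landsberg \cite{Landsberg} in connection with Severi varieties.

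Section~\ref{conseq} derives the bound for the codegree and the description of the forms with a small residual factor. It characterizes the cloned determinant by its invariants, gives an answer to a question in \cite{CuRaSi2} on the duals of degenerations, and ends with examples showing sharpness.

The principal statements are Theorem~\ref{main}, Theorem~\ref{codegree}, Corollary~\ref{residual} and Corollary~\ref{degenerations}. The ground field is $\CC$.

\section{Notation and preliminaries}\label{basic}

Let $V$ be a vector space of dimension $n$ and let $f\in \Sym(V^*)$ be an irreducible form of degree $d\geq 2$. Write $H(f)$ for its Hessian matrix, $h(f)=\det H(f)$, and $\rho$ for the rank of $H(f)$ at a general point of $V$. Let $X\subset V$ be the zero set of $f$ and let $Y\subset V^*$ be the affine cone over the dual variety $V(f)^*$. Set $k=\dim V(f)^*$, so that $k\geq 1$ and $\dim Y=k+1$. Segre's formula \cite{Segre} says that $H(f)$ has rank $k+2$ modulo $f$.

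If $E\subset V^*$ is a subspace, an element $q\in S^2E$ is regarded as a symmetric linear map $E^*\to E$, as the quadratic form $q(u)=\langle u,qu\rangle$ on $E^*$, and as the induced quadratic form on $V$. It is {\em nondegenerate} if the map $E^*\to E$ is invertible.

A {\em composition algebra} is a unital algebra $\AAA$ with a nondegenerate multiplicative quadratic form. By Hurwitz's theorem its dimension $a$ is $1,2,4$ or $8$, and it is associative if and only if $a\leq 4$ (see \cite[Chapter 1]{SV}). Let $\mathcal H_d(\AAA)$ be the space of matrices (\ref{hermitian}), of dimension $d+a\binom d2$, and let $\Det$ be its determinant. This is an irreducible form of degree $d$, equal to $1$ at the identity matrix. For associative $\AAA$ it vanishes exactly on the matrices that are singular as operators on $\AAA^d$. We refer to \cite{Jacobson} and \cite{Zak1} for these facts and for Scorza varieties.

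By the reflexivity theorem \cite[Chapter 1]{GKZ}, the variety
$$\mathcal N=\{(v,[\eta])\,|\,\eta\in Y\setminus\{0\}\ \mbox{is a smooth point and}\ v\in (T_\eta Y)^\perp\}$$
projects birationally to $X$, with inverse $v\mapsto (v,[df_v])$. Let $X^\circ\subset X$ be a dense open set of smooth points on which this inverse is an open embedding.

Let $x\in X^\circ$ and let $e\in V$ satisfy $df_x(e)\neq 0$. Let $y$ be the multiple of $df_x$ with $y(e)=1$, and set
$$T=T_yY\subset V^*,\qquad W=T^\perp\subset V,\qquad E=T\cap e^\perp .$$
Thus $x\in W$, $T=\CC y\oplus E$ and $\dim E=k$. The following is a form of the classical duality between second fundamental forms.

\begin{Proposition}\label{local}
With this notation one has:
\begin{enumerate}
\item[{\rm (i)}] $f\in (y)+(T)^2$. Hence there are a unique form $\phi$ on $W$ of degree $d-1$ and a unique $S^2E$-valued form $\psi$ on $W$ of degree $d-2$ such that
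$$f\equiv \phi\, y-\psi \pmod{y(T)+(T)^3}.$$
Moreover, $\phi=\partial_ef|_W$ and $\phi(x)\neq 0$.
\item[{\rm (ii)}] There is a linear map $A:W\to S^2E^*$ such that $\psi(w)A(w)=\phi(w)\Id_E$ for all $w\in W$.
\item[{\rm (iii)}] Let $w\in W$ with $\phi(w)\neq 0$. For small $z\in V$, the root near $0$ of the polynomial $\lambda\mapsto f(w+z-\lambda e)$ is
$$y(z)-\frac{\psi(w)(z)}{\phi(w)}+O(z^3).$$
\end{enumerate}
\end{Proposition}

\demo Choose a complement of $W$ in $\ker y$ and identify it with $E^*$. A vector of $V$ is then written $w+u+se$, with $w\in W$, $u\in E^*$ and $s\in\CC$.

(i) At the points of $W$ near $x$, hence on all of $W$, the form $f$ vanishes and its differential is a multiple of $y$. Thus, if $w,u,s$ are given weights $0,1,2$, then
\begin{equation}\label{expansion}
f=\phi(w)s-\psi(w)(u)+\mbox{terms of weight at least } 3 ,
\end{equation}
which is the assertion.

(ii) Near $y$, the variety $Y\cap\{e=1\}$ is a graph $t\mapsto y+t+\theta(t)$, with $t\in E$, $\theta(t)\in W^*$ and $\theta(t)=O(t^2)$. Define $A$ by $\langle w,\theta(t)\rangle=\frac14\langle A(w)t,t\rangle+O(t^3)$. The vector $w+u+se$ annihilates the tangent space to $Y$ at the point with parameter $t$ if and only if $s+\langle u,t\rangle+\langle w,\theta(t)\rangle$ vanishes together with its derivative in $t$. Solving for $u$ and $s$ gives
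$$u=-\tfrac12A(w)t+O(t^2),\qquad s=\tfrac14\langle A(w)t,t\rangle+O(t^3).$$
These formulas express the projection $\mathcal N\to X$ in the coordinates $(w,t)$. As it is a local isomorphism at $(x,0)$, the map $A(x)$ is invertible. Substituting in (\ref{expansion}) and taking the terms of order two in $t$ gives $\phi A=A\psi A$. Cancel $A$ on the left.

(iii) By (\ref{expansion}), near $w$ the hypersurface $X$ is the graph $s=\psi(u)/\phi+O(u^3)$.
\qed

\medskip

We will use the {\em uniform position principle}. Let $\mathcal P$ be the variety of tuples $(x,e,\lambda_1,\ldots,\lambda_d)$ such that $f(e)\neq 0$ and the $\lambda_i$ are distinct roots of $f(x-\lambda e)$. The monodromy group of the line sections of an irreducible plane curve is the full symmetric group \cite[Chapter III, \S 1]{ACGH}. Applying this to a general plane section of $V(f)$, we see that $\mathcal P$ is irreducible. The symmetric group acts on $\mathcal P$. Therefore, at a general point of $\mathcal P$, a rank or dimension attached to a list of distinct indices does not change when the indices are permuted. The same holds on an equivariant vector bundle over an open subset of $\mathcal P$.

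\section{The section by a general line}\label{line}

Fix a general point $(x,e,\lambda_1,\ldots,\lambda_d)$ of $\mathcal P$, and rescale $f$ so that $f(e)=1$. Each point $x_i=x-\lambda_ie$ lies in $X^\circ$, and $df_{x_i}(e)\neq0$ because the roots are simple. So Proposition~\ref{local} provides data $y_i,T_i,W_i,E_i,\phi_i,\psi_i,A_i$. Set
$$U=T_1+\cdots+T_d,\qquad U_0=E_1+\cdots+E_d,\qquad \ft=U_0^\perp\subset V .$$
Since $E_i$ annihilates $e$ and $x_i$, the space $\ft$ contains $e$ and $x$. Note that $y_i(x)=\lambda_i$. For $v\in\ft$, the vector
$$w_i(v):=v-y_i(v)e$$
is annihilated by $y_i$ and $E_i$, hence lies in $\ft\cap W_i$.

\subsection{The Reiss relation}

Item (ii) below is the Reiss relation (see \cite[Chapter 5, \S 2]{GH}), written for all the lines of $\ft$ through $e$ at once.

\begin{Proposition}\label{reiss}
One has:
\begin{enumerate}
\item[{\rm (i)}] $f(v-\lambda e)=\prod_{i}(y_i(v)-\lambda)$ for $v\in\ft$. In particular, $\phi_i=\prod_{j\neq i}y_j$ on $\ft\cap W_i$.
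\item[{\rm (ii)}] For general $v\in\ft$, and for $v=x$, the following holds in $S^2V^*$:
$$\sum_{i=1}^d\frac{\psi_i(w_i(v))}{\phi_i(w_i(v))}=0 .$$
\item[{\rm (iii)}] $\dim U\geq\rho$ and $\dim U_0\leq dk/2$. Consequently, the restrictions of $y_1,\ldots,y_d$ to $\ft$ span a space of dimension at least $\rho-dk/2$.
\end{enumerate}
\end{Proposition}

\demo (i) Since $w_i(v)\in W_i\subset X$, each $y_i(v)$ is a root of $f(v-\lambda e)$. These $d$ roots are distinct at $v=x$, hence for general $v\in\ft$. This gives the product formula, and its derivative in $\lambda$ gives $\phi_i$.

(ii) Let $v\in\ft$ be such that the $y_i(v)$ are distinct. By Proposition~\ref{local} (iii), for small $z\in V$ the roots of $f(v+z-\lambda e)$ are
\begin{equation}\label{roots}
y_i(v)+y_i(z)-\frac{\psi_i(w_i(v))(z)}{\phi_i(w_i(v))}+O(z^3),\qquad i=1,\ldots,d .
\end{equation}
Their sum is, up to sign, the coefficient of $\lambda^{d-1}$, which has degree at most one in $z$. So the quadratic terms add up to zero.

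(iii) Take $v=x$. The product of the roots (\ref{roots}) is $f(x+z)$, so its quadratic term lies in $S^2U$. As $x$ is general, $\rho\leq\dim U$.

By Proposition~\ref{local} (ii), the form $\psi_i(x_i)/\phi_i(x_i)$ is nondegenerate on $E_i^*$. The orthogonal sum of these forms is nondegenerate on the $dk$-dimensional space $\bigoplus_iE_i^*$. By (ii), the image of the natural map $V\to\bigoplus_iE_i^*$ is totally isotropic. This image has dimension $\dim U_0$, whence $\dim U_0\leq dk/2$.

Finally, the restrictions of the $y_i$ to $\ft$ span $U/U_0$.
\qed

\medskip

Since there are only $d$ forms $y_i$, item (iii) contains Segre's inequality $2\rho\leq d(k+2)$.

\subsection{The structure of the tangent spaces}

From here to the end of Section~\ref{rep} we assume that
\begin{equation}\label{hyp}
dk<2(\rho-2).
\end{equation}

\begin{Proposition}\label{peirce}
One has $d\geq 3$ and $k=a(d-1)$ for an integer $a\geq 1$. Moreover, there are a $3$-dimensional subspace $\Pi\subset\ft$, subspaces $E_{i,j}=E_{j,i}\subset V^*$ of dimension $a$ and nondegenerate forms $q_{i,j}=q_{j,i}\in S^2E_{i,j}$ {\rm (}$i\neq j${\rm )} such that:
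\begin{enumerate}
\item[{\rm (i)}] any three of the $y_i$ are linearly independent on $\Pi$;
\item[{\rm (ii)}] $\psi_i=\sum_{j\neq i}\big(\prod_{h\neq i,j}y_h\big)\,q_{i,j}$ on $\Pi\cap W_i$;
\item[{\rm (iii)}] $E_i=\bigoplus_{j\neq i}E_{i,j}$.
\end{enumerate}
\end{Proposition}

\demo By (\ref{hyp}) and Proposition~\ref{reiss} (iii), the map $(y_1,\ldots,y_d):\ft\to\CC^d$ has rank at least $3$. In particular, $d\geq 3$. The images of $x$ and $e$ are independent. Let $\Pi$ be spanned by $x$, $e$ and a general vector of $\ft$. Then some three of the $y_i$ are independent on $\Pi$. The spaces $\ft$ form an equivariant vector bundle over an open subset of $\mathcal P$, so uniform position gives (i).

\smallskip

{\sc Claim:} The forms $y_j-y_i$ ($i<j$) are pairwise non-proportional on $\Pi$.

\smallskip

The restrictions $p_i=y_i|_\Pi$ are points of the affine plane $\{p\in\Pi^*\,|\,p(e)=1\}$, and no three are collinear. This settles the case of two pairs with a common index. Suppose that the lines $p_1p_2$ and $p_3p_4$ are parallel. By uniform position, so are $p_1p_3$ and $p_2p_4$, and so are $p_1p_4$ and $p_2p_3$. The four points would form a parallelogram with parallel diagonals, which is absurd. This proves the claim.

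\smallskip

The space $\Pi\cap W_i=\Pi\cap\ker y_i$ has dimension $2$. On it the $d-1$ forms $y_h$ ($h\neq i$) are pairwise non-proportional, so the products $\prod_{h\neq i,j}y_h$ are a basis of the binary forms of degree $d-2$. Therefore (ii) holds for unique elements $q_{i,j}\in S^2E_i$. Since $y_j(w_i(v))=y_j(v)-y_i(v)$, items (i) and (ii) of Proposition~\ref{reiss} now yield
$$\sum_{i<j}\frac{q_{i,j}-q_{j,i}}{y_j(v)-y_i(v)}=0\qquad\mbox{for general } v\in\Pi .$$
By the claim, the functions $1/(y_j-y_i)$ are linearly independent on $\Pi$. Hence $q_{i,j}=q_{j,i}$.

Let $E_{i,j}\subset E_i\cap E_j$ be the image of $q_{i,j}$, so that $q_{i,j}$ is a nondegenerate element of $S^2E_{i,j}$. As $\psi_i(x_i)$ is nondegenerate, (ii) shows that $E_i=\sum_{j\neq i}E_{i,j}$. Let $v_j$ span the line $\Pi\cap W_i\cap\ker y_j$. Evaluating $A_i\psi_i=\phi_i\Id$ at $v_j$ gives $E_{i,j}\subset\ker A_i(v_j)$. The $A_i(v_j)$ correspond to distinct points of a pencil with an invertible member $A_i(x_i)$. Their kernels are thus eigenspaces of one operator for distinct eigenvalues, and (iii) follows. By uniform position all the $E_{i,j}$ have the same dimension $a$, so $k=a(d-1)$.
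\qed

\medskip

The spaces just found need not be independent in $V^*$. Form their external direct sum
$$L=\bigoplus_{i}\CC y_i\ \oplus\ \bigoplus_{i<j}E_{i,j},\qquad \dim L=d+a\binom d2=d+\frac{dk}2 .$$
The natural map $L\to V^*$ has image $U$. Let $B$ be its kernel. By Proposition~\ref{reiss} (iii) and (\ref{hyp}),
\begin{equation}\label{codim}
\dim B\leq d+\frac{dk}{2}-\rho\leq d-3 .
\end{equation}
For $S\subset\{1,\ldots,d\}$, let $L_S\subset L$ be the sum of the summands $\CC y_i$ and $E_{i,j}$ having at least one index in $S$. It maps onto $\sum_{i\in S}T_i$. By Proposition~\ref{peirce} (iii), $B\cap L_{\{i\}}=0$ for every $i$.

\begin{Lemma}\label{relations}
If $|S|\geq2$, then $\dim (B\cap L_S)\leq |S|-2$.
\end{Lemma}

\demo One has $\dim(B\cap L_S)=\dim L_S-\dim\sum_{i\in S}T_i$. By uniform position this number depends only on $s=|S|$; call it $\beta_s$. The sequence $\beta_s$ is nondecreasing.

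Suppose that $\beta_s=\beta_{s+1}$ for some $s\leq d-2$. If $S,S'$ have $s$ elements and $S\cup S'$ has $s+1$, then $B\cap L_S=B\cap L_{S\cup S'}=B\cap L_{S'}$. Any two $s$-subsets are linked by such exchanges, so $B\cap L_S$ is contained in $L_{S'}$ for all $s$-subsets $S'$. The intersection of these $L_{S'}$ is zero, since every pair of indices is avoided by some $S'$. Thus $\beta_s=0$.

Consequently, if $\beta_s>0$ and $s\leq d-1$, the sequence increases strictly from $s$ to $d-1$. By (\ref{codim}),
$$\beta_s\leq\beta_{d-1}-(d-1-s)\leq s-2 .$$
For $s=d$ the assertion follows from (\ref{codim}) directly.
\qed

\section{The determinantal representation}\label{rep}

\subsection{Intersections of monomial ideals modulo linear forms}

Let $\mathcal R$ be a polynomial ring and let $I_1,\ldots,I_p$ be monomial ideals. Assume that each $I_i$ is generated by monomials in a certain set of variables and contains a power of each variable of this set. Let $L_i$ be the span of these variables, and put $L_S=\sum_{i\in S}L_i$ and $I=I_1\cap\cdots\cap I_p$.

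\begin{Lemma}\label{lifting}
Let $B\subset\mathcal R$ be a vector space of linear forms.
\begin{enumerate}
\item[{\rm (a)}] If $\dim(B\cap L_S)\leq|S|-2$ whenever $|S|\geq 2$, then $\bigcap_i\big(I_i+(B)\big)=I+(B)$.
\item[{\rm (b)}] If $\dim(B\cap L_S)\leq|S|-1$ whenever $|S|\geq 1$, then $I\cap(B)=I\cdot(B)$.
\end{enumerate}
\end{Lemma}

\demo Write $\Tor_j(-)$ for $\Tor_j^{\mathcal R}(-,\mathcal R/(B))$, and set $I_S=\sum_{i\in S}I_i$. The module $\mathcal R/I_S$ has a finite filtration with quotients isomorphic to $\mathcal R/(L_S)$. The Koszul complex of $B$ shows that $\Tor_j(\mathcal R/(L_S))=0$ for $j>\dim(B\cap L_S)$. Hence
\begin{equation}\label{tor}
\Tor_j(\mathcal R/I_S)=0\qquad\mbox{for } j>\dim(B\cap L_S).
\end{equation}
Let $C^s=\bigoplus_{|S|=s}\mathcal R/I_S$, with the usual alternating maps. The complex
$$0\to\mathcal R/I\to C^1\to C^2\to\cdots\to C^p\to0$$
is exact. Indeed, its component at a monomial $\mu$ is zero if $\mu\in I$, and otherwise it is the augmented cochain complex of the simplex with vertex set $\{i\,|\,\mu\notin I_i\}$. Break it into short exact sequences $0\to D^s\to C^s\to D^{s+1}\to0$, with $D^1=\mathcal R/I$ and $D^{p+1}=0$. Then $\Tor_j(D^s)$ vanishes whenever $\Tor_j(C^s)$ and $\Tor_{j+1}(D^{s+1})$ do.

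(a) By (\ref{tor}), $\Tor_{s-1}(C^s)=0$ for $s\geq2$. Descending induction gives $\Tor_1(D^2)=0$. Therefore $\mathcal R/(I+(B))\to\bigoplus_i\mathcal R/(I_i+(B))$ is injective.

(b) By (\ref{tor}), $\Tor_s(C^s)=0$ for $s\geq1$. Descending induction gives $\Tor_1(\mathcal R/I)=0$, and this module is $(I\cap(B))/I\cdot(B)$.
\qed

\subsection{The structure of the form}

\begin{Theorem}\label{main}
Let $f\in\Sym(V^*)$ be an irreducible form of degree $d\geq2$, let $\rho$ be the rank of its Hessian matrix and let $k=\dim V(f)^*$. Assume that $dk<2(\rho-2)$. Then:
\begin{enumerate}
\item[{\rm (i)}] $d\geq3$ and $k=a(d-1)$, where either $a\in\{1,2,4\}$, or $a=8$ and $d=3$.
\item[{\rm (ii)}] $f=\Det\circ\iota$ for a linear map $\iota:V\to\mathcal H_d(\AAA)$, where $\AAA$ is the composition algebra of dimension $a$. The image of $\iota$ has codimension at most $d+dk/2-\rho\leq d-3$.
\item[{\rm (iii)}] The transpose of $\iota$ maps the Scorza variety $V(\Det)^*$ birationally onto $V(f)^*$.
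\end{enumerate}
\end{Theorem}

\demo We prove (i) and (ii) together, keeping the notation of Section~\ref{line}. The normalization $f(e)=1$ is harmless, since a constant can be absorbed in $\iota$.

Let $J=L^*$ and let $\iota:V\to J$ be the transpose of $L\to V^*$. Its image is $B^\perp$, whose codimension is bounded in (\ref{codim}). A point of $J$ has components $z_i\in\CC$ and $z_{i,j}=z_{j,i}\in E_{i,j}^*$, which we call {\em diagonal} and {\em off-diagonal}. The space $\ft$ maps to diagonal points, and $\iota(e)$ has all $z_i=1$. Give $\Sym(L)$ the $\mathbb N^d$-grading in which $z_i$ has multidegree $2\epsilon_i$ and the coordinates of $z_{i,j}$ have multidegree $\epsilon_i+\epsilon_j$, where $\epsilon_1,\ldots,\epsilon_d$ is the standard basis. The $i$th entry of a multidegree is called its $i$th {\em weight}.

\medskip

{\sc Claim 1:} $f=F\circ\iota$ for a form $F\in\Sym(L)$ of multidegree $(2,\ldots,2)$.

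\smallskip

Choose a complement $Z$ of $U$ in $V^*$ and set $\mathcal R=\Sym(L\oplus Z)$, giving $Z$ multidegree zero. Then $\mathcal R/(B)=\Sym(V^*)$. Let $I_i\subset\mathcal R$ be the ideal spanned by the monomials of $i$th weight at least $2$. Its image in $\Sym(V^*)$ is $(y_i)+(T_i)^2$, which contains $f$ by Proposition~\ref{local} (i). By Lemma~\ref{relations} and Lemma~\ref{lifting} (a), $f$ is the image of a form $F\in I_1\cap\cdots\cap I_d$ of degree $d$.

The weights of each monomial of $F$ add up to at least $2d$. The weights of a variable add up to $2$ if it lies in $L$, and to $0$ if it lies in $Z$. Hence no variable of $Z$ occurs in $F$, and all the weights equal $2$. This proves the claim.

\medskip

Since its $i$th weight is $2$, we can write
$$F=\Phi_i\,z_i-\Psi_i(u),\qquad u=(z_{i,j})_{j\neq i}\in E_i^*,$$
where $\Phi_i$ and the $S^2E_i$-valued form $\Psi_i$ involve only the variables without the index $i$. The uniqueness in Proposition~\ref{local} (i) gives
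\begin{equation}\label{restrict}
\phi_i=\Phi_i\circ\iota,\qquad\psi_i=\Psi_i\circ\iota\qquad\mbox{on } W_i .
\end{equation}
The multidegree also shows that
\begin{equation}\label{low}
F=\prod_iz_i-\sum_{i<j}q_{i,j}(z_{i,j})\prod_{h\neq i,j}z_h+\mbox{terms of off-diagonal degree at least } 3 .
\end{equation}
Here the first coefficient is $f(e)=1$, and the quadratic forms are the $q_{i,j}$ by comparing (\ref{restrict}) on $\Pi\cap W_i$ with Proposition~\ref{peirce} (ii).

Now take $i=1$ and write $\Phi=\Phi_1$, $\Psi=\Psi_1$. These belong to, or have entries in, the polynomial ring $\mathcal R'=\Sym(L/L_{\{1\}})$ in the variables with indices in $\{2,\ldots,d\}$. For the rest of the proof the indices $j,h,p$ range over this set. Let $K_j=E_{1,j}^*$, with the quadratic form $q_{1,j}$, and let $K=E_1^*$ be the orthogonal sum of the $K_j$. Identify $K$ with its dual. Then $\Psi$ and $A_1$ take values in the symmetric operators on $K$.

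Put $\mathbf 2=2\epsilon_2+\cdots+2\epsilon_d$. The form $\Phi$ has multidegree $\mathbf 2$, and the block $\Psi_{j,h}:K_h\to K_j$ has multidegree $\mathbf 2-\epsilon_j-\epsilon_h$. Let $\mathfrak m\subset\mathcal R'$ be the ideal of the off-diagonal variables. By these multidegrees and (\ref{low}), one has modulo $\mathfrak m^2$
\begin{equation}\label{firstorder}
\Phi\equiv\prod_pz_p,\qquad \Psi_{j,j}\equiv\prod_{p\neq j}z_p\cdot\Id,\qquad \Psi_{j,h}\equiv-\prod_{p\neq j,h}z_p\cdot\alpha_{j,h}\quad(j\neq h),
\end{equation}
where $\alpha_{j,h}:K_h\to K_j$ depends linearly on $z_{j,h}$ alone, and $\alpha_{h,j}=\alpha_{j,h}^t$. Consider the symmetric matrix of linear forms
$$M=\left(\begin{matrix}
z_2\Id&\alpha_{2,3}&\ldots&\alpha_{2,d}\\
\alpha_{3,2}&z_3\Id&\ldots&\alpha_{3,d}\\
\vdots&\vdots&\ddots&\vdots\\
\alpha_{d,2}&\alpha_{d,3}&\ldots&z_d\Id
\end{matrix}\right).$$

{\sc Claim 2:} $\Psi M=\Phi\,\Id$. Consequently, $F=\Phi\cdot\big(z_1-\langle u,M^{-1}u\rangle\big)$.

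\smallskip

Set $G=\Psi M-\Phi\,\Id$. By (\ref{firstorder}), its entries lie in $\mathfrak m^2$. On $W_1$, Proposition~\ref{local} (ii) and (\ref{restrict}) give
$$G\circ\iota=\psi_1\cdot(M\circ\iota-A_1).$$
The point $\iota(x_1)$ is diagonal, so the left side vanishes to second order at $x_1$. As $\psi_1(x_1)$ is invertible, the linear map $M\circ\iota-A_1$ vanishes to second order at $x_1$, hence identically. Thus $G\circ\iota=0$ on $W_1$. In other words, the entries of $G$ lie in the ideal $(B')\subset\mathcal R'$, where $B'$ is the image of $B$ in $L/L_{\{1\}}$.

An entry $g$ of the block $G_{j,h}$ has degree $d-1$ and multidegree $\mathbf 2-\epsilon_j+\epsilon_h$. Call its weights $\omega_2,\ldots,\omega_d$; they are positive and add up to $2(d-1)$. Let $I'_p\subset\mathcal R'$ be spanned by the monomials of $p$th weight at least $\omega_p$, and let $I'=\bigcap_pI'_p$. For nonempty $S\subset\{2,\ldots,d\}$, Lemma~\ref{relations} gives
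$$\dim\big(B'\cap (L_{S\cup\{1\}}/L_{\{1\}})\big)=\dim (B\cap L_{S\cup\{1\}})\leq|S|-1 .$$
So Lemma~\ref{lifting} (b) applies, and $g\in I'\cap(B')=I'\cdot(B')$. But every monomial in $I'$ has degree at least $d-1$, so $I'\cdot(B')$ is zero in degree $d-1$. Hence $g=0$, as claimed.

\medskip

For $j\neq h$, let $\mathcal A_{j,h}\subset{\rm Hom}(K_h,K_j)$ be the space of values of $\alpha_{j,h}$.

\smallskip

{\sc Claim 3:} One has $\alpha_{j,h}\alpha_{j,h}^t=q_{j,h}(z_{j,h})\Id$. Moreover, $\mathcal A_{j,p}\,\mathcal A_{p,h}\subset\mathcal A_{j,h}$ for distinct $j,p,h$.

\smallskip

Set all off-diagonal components other than $z_{j,h}$ equal to $0$, and all diagonal ones other than $z_j,z_h$ equal to $1$. By the multidegrees, (\ref{low}) and (\ref{firstorder}), this gives $\Phi=z_jz_h-q_{j,h}(z_{j,h})$, $\Psi_{j,j}=z_h\Id$ and $\Psi_{j,h}=-\alpha_{j,h}$. The $(j,j)$ block of Claim 2 is then the first assertion. Since $q_{j,h}$ is nondegenerate, polarization shows that $z_{j,h}\mapsto\alpha_{j,h}$ is injective. Thus $\mathcal A_{j,h}$ has dimension $a$ and carries the nondegenerate form $q_{j,h}$.

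For the second assertion, note that $\Psi_{j,j}$ has $j$th weight zero, so it involves no variable with index $j$. When the off-diagonal variables with index $j$ vanish, Claim 2 shows that $\Psi_{j,j}$ is a scalar operator. Hence it is always scalar, and so is the $(j,j)$ block of $M^{-1}$.

Now keep only the off-diagonal components with both indices in $\{j,p,h\}$, and set the diagonal ones other than $z_j,z_h$ equal to $1$. Put $\gamma=\alpha_{j,p}\alpha_{p,h}$ and $\alpha=\alpha_{j,h}$. Eliminating the index $p$ from $M$ leaves the Schur complement
$$\left(\begin{matrix}\xi\,\Id&\alpha-\gamma\\(\alpha-\gamma)^t&\xi'\,\Id\end{matrix}\right),\qquad \xi=z_j-q_{j,p}(z_{j,p}),\quad\xi'=z_h-q_{p,h}(z_{p,h}).$$
So the $(j,j)$ block of $M^{-1}$ is the inverse of $\xi\,\Id-(\alpha-\gamma)(\alpha-\gamma)^t/\xi'$. It follows that $(\alpha-\gamma)(\alpha-\gamma)^t$ is scalar for all $\alpha\in\mathcal A_{j,h}$, and hence so is $\alpha\gamma^t+\gamma\alpha^t$. The latter scalar is linear in $\alpha$. By nondegeneracy there is $\gamma_0\in\mathcal A_{j,h}$ such that $\gamma'=\gamma-\gamma_0$ satisfies
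$$\alpha\gamma'^t+\gamma'\alpha^t=0\qquad\mbox{for all }\alpha\in\mathcal A_{j,h}.$$
Let $t\in K_j$ be non-isotropic. The map $\alpha\mapsto\alpha^tt$ is a similarity from $\mathcal A_{j,h}$ to $K_h$, hence is bijective. The last identity says that $\gamma'^tt$ is orthogonal to its image. Thus $\gamma'^tt=0$ for general $t$, and $\gamma=\gamma_0\in\mathcal A_{j,h}$. This proves the claim.

\medskip

It remains to identify $F$. Suppose first that $d\geq4$. For each $j\geq3$ choose an element of norm one in $\mathcal A_{2,j}$. It is an isometry, which we use to identify $K_j$ with $K_2$. By Claim 3, every $\mathcal A_{j,h}$ now contains the identity, and $\mathcal A_{j,p}=\mathcal A_{j,h}=\mathcal A_{p,h}$ for distinct $j,p,h$. So all these spaces coincide with a single subalgebra $\AAA\subset{\rm End}(K_2)$ of dimension $a$. It is closed under transposition, and $\alpha\mapsto\alpha\alpha^t$ is a nondegenerate multiplicative quadratic form on it. Thus $\AAA$ is an associative composition algebra, with transposition as its conjugation, and $a\leq4$.

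Evaluation at a vector of norm one identifies $\AAA$ with $K_2$, as a quadratic space and as a left module. Then $K=\AAA^{d-1}$, the matrix $M$ ranges over $\mathcal H_{d-1}(\AAA)$, and $J$ is identified with the space $\mathcal H_d(\AAA)$ of matrices
$$\left(\begin{matrix}z_1&\overline u^{\,t}\\u&M\end{matrix}\right).$$
By Claim 2, $F$ vanishes on those with $M$ invertible and $z_1=\overline u^{\,t}M^{-1}u$. These matrices are singular and form a set of codimension one, so they are dense in the irreducible hypersurface $\Det=0$. Hence $\Det$ divides $F$. Both have degree $d$ and value $1$ at the identity, so $F=\Det$.

Suppose now that $d=3$. By Claim 3, the bilinear map $\mathcal A_{2,3}\times K_3\to K_2$ multiplies the norms. Choose $\alpha_0\in\mathcal A_{2,3}$ and $u_0\in K_3$ of norm one, and identify both spaces with $K_2$ through $u\mapsto\alpha_0u$ and $\alpha\mapsto\alpha u_0$. This makes $K_2$ a composition algebra $\AAA$ with unit $\alpha_0u_0$, so $a\in\{1,2,4,8\}$. Denote its norm by $q$. Claim 2 reads
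$$F=z_1z_2z_3-z_1q(\alpha)-z_3q(u_2)-z_2q(u_3)+2\langle u_2,\alpha u_3\rangle ,$$
which is the determinant of $\mathcal H_3(\AAA)$. This completes the proof of (i) and (ii).

\medskip

(iii) By the chain rule, the Gauss map $V(f)\dashrightarrow V(f)^*$ is the composite of the map $\sigma:v\mapsto[d\,\Det_{\iota(v)}]\in V(\Det)^*$ with the transpose of $\iota$. Both dual varieties have dimension $a(d-1)$. Hence $\sigma$ is dominant and $V(\Det)^*\dashrightarrow V(f)^*$ is generically finite. A general fiber of the Gauss map is irreducible, being open in a linear space, so $\sigma$ is constant on it. Thus $\sigma$ induces a rational inverse.
\qed

\section{Small codegree and degenerations of generic matrices}\label{conseq}

\subsection{The codegree and the residual factor}

The {\em codegree} of a projective variety is the degree of its dual. Segre's bound for it, in the setting below, is $2(N+1)/(k+2)$.

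\begin{Theorem}\label{codegree}
Let $\mathcal Y\subset\pp^N$ be an irreducible variety of dimension $k\geq1$, possibly singular, whose dual is a hypersurface of degree $d$ with non-vanishing Hessian. Then
$$d\geq\frac{2(N-1)}{k},$$
unless $\mathcal Y$ is a birational projection of a Scorza variety of codegree $d$ from a {\rm (}possibly empty{\rm )} linear space of dimension at most $d-4$.
\end{Theorem}

\demo Apply Theorem~\ref{main} to the equation of the dual, with $\rho=n=N+1$. The map $\iota$ is injective since the Hessian does not vanish. So its transpose is a linear projection, whose kernel has dimension at most $d-3$ as a vector space.
\qed

\medskip

For curves and surfaces the bound reads $d\geq2N-2$ and $d\geq N-1$; compare \cite[Section 3]{Zak2}.

\begin{Corollary}\label{residual}
Let $f$ be an irreducible form of degree $d\geq3$ in $n$ variables with $h(f)\neq0$. Write $h(f)=f^{n-k-2}g$ and $r=\deg g$. The following are equivalent:
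\begin{enumerate}
\item[{\rm (a)}] $r<2d-4$.
\item[{\rm (b)}] Up to a linear change of variables, $f$ is the restriction of $\Det$ to a subspace of codimension $c\leq d-3$ of some $\mathcal H_d(\AAA)$.
\end{enumerate}
In this case $r=2c$. In particular, $r$ takes no odd value below $2d-3$.
\end{Corollary}

\demo Since $r=d(k+2)-2n$, condition (a) is the inequality $dk<2(n-2)$, and (b) follows from Theorem~\ref{main}. Conversely, assume (b). By the chain rule, $k\leq a(d-1)$, and therefore $r\leq 2\dim\mathcal H_d(\AAA)-2n=2c<2d-4$. Theorem~\ref{main} now gives $k=a'(d-1)$ with $a'\leq a$ and $n\leq d+a'\binom d2$. As $c<\binom d2$, we must have $a'=a$. Hence $r=2c$.
\qed

\medskip

For $r=0$ this is the statement of the complete divisibility conjecture, the case $d=2$ being that of smooth quadrics. For $d\geq4$, the forms whose residual factor is a quadric are all hyperplane sections of the determinants of (\ref{hermitian}).

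\subsection{Recognizing degenerations}

It is asked in \cite[Section 4]{CuRaSi2} whether every ``reasonable'' degeneration of the $d\times d$ generic symmetric matrix has a dual variety of dimension $d-1$. Item (a) below gives a sufficient condition that depends only on the Hessian rank. Item (b) shows that the invariants found there for the cloned determinant characterize it. Item (c) is a global counterpart of the rigidity theorem of \cite{LMR}.

\begin{Corollary}\label{degenerations}
Let $f$ be an irreducible form of degree $d\geq3$.
\begin{enumerate}
\item[{\rm (a)}] If $f$ is the determinant of a $d\times d$ symmetric matrix of linear forms and $\rho>\frac12d(d-2)+2$, then $k=d-1$.
\item[{\rm (b)}] Assume that $d\geq4$, $n=\binom{d+1}2-1$, $k\leq d-1$ and $h(f)\neq0$. Then $f$ is linearly equivalent to the generic symmetric determinant restricted to the hyperplane $x_{1,1}+\cdots+x_{p,p}=0$, for some $2\leq p\leq d$, and its polar map has degree $p-1$. In particular, if $f$ is homaloidal, it is equivalent to the determinant obtained by identifying two diagonal entries.
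\item[{\rm (c)}] If $k\leq2d-2$ and $\rho\geq d^2-d+3$, then $f$ is the determinant of a $d\times d$ matrix of linear forms. In particular, an irreducible limit of such determinants with $\rho\geq d^2-d+3$ is itself such a determinant.
\end{enumerate}
\end{Corollary}

\demo (a) The chain rule gives $k\leq d-1$. If $k\leq d-2$, then $dk<2(\rho-2)$, and Theorem~\ref{main} (i) would make $k$ a positive multiple of $d-1$.

(b) One has $dk\leq d(d-1)<d(d+1)-6=2(n-2)$. Theorem~\ref{main} applies with $a=1$, so $f$ is the restriction of the symmetric determinant to a hyperplane $\tr(bx)=0$. After a congruence, $b$ is diagonal with $p$ ones and $d-p$ zeros.

The map $d\log f$ sends $x$ to the class of $x^{-1}$ modulo $b$. It is homogeneous of degree $-1$, so it has the same degree as the polar map. Its fiber over the class of $y$ corresponds to the values $s$ for which $y+sb$ is invertible and $\tr(b(y+sb)^{-1})=0$. These are the critical points of $\det(y+sb)$ that are not roots. For general $y$ this is a general polynomial of degree $p$ in $s$, as one sees already with diagonal $y$. So the degree is $p-1$, and $h(f)\neq0$ forces $p\geq2$. For $p=2$, the hyperplane is congruent to $x_{d-1,d-1}=x_{d,d}$.

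(c) Here $dk\leq2d(d-1)<2(\rho-2)$, so Theorem~\ref{main} applies with $a\leq2$. For the second assertion we follow \cite{LMR}. By Segre's formula and the chain rule, a $d\times d$ determinant of linear forms divides all the $(2d+1)$-minors of its Hessian matrix. This is a closed condition on nonzero forms. Hence an irreducible limit has $k\leq2d-2$.
\qed

\subsection{Sharpness}

The first two examples satisfy $dk=2(\rho-2)$. To check that their Hessians do not vanish, we use the following consequence of Euler's identity: where $f\neq0$, the kernel of $H(f)$ is contained in the kernel of the Hessian of $\log f$.

\begin{Example}\rm
Let $f$ be the resultant of two binary forms of degree $m\geq2$, so $d=2m$ and $n=2m+2$. The dual variety is $\pp^1\times\pp^1$ embedded by $\mathcal O(1,m)$, so $k=2$. Write the two forms as
$$(1+u_0)x^m+\sum_{i=1}^mu_ix^{m-i}y^i,\qquad (1+v_0)y^m+\sum_{i=1}^mv_iy^{m-i}x^i .$$
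By Newton's identities, the quadratic part of $\log f$ at $u=v=0$ is $-\frac m2(u_0^2+v_0^2)-\sum_{i=1}^mi\,u_iv_i$. It is nondegenerate, so $\rho=n$ and $dk=2(\rho-2)$. Since $d-1$ does not divide $k$, Theorem~\ref{main}, Theorem~\ref{codegree} and Corollary~\ref{residual} are sharp in every even degree $d\geq4$.
\end{Example}

\begin{Example}\rm
Let $f=\det(Q^tQ)$, where $Q$ is a generic $p\times2$ matrix and $p\geq15$. The dual variety is the Segre product of $\pp^1$ with a smooth quadric of dimension $p-2$. Thus $d=4$, $n=2p$ and $k=p-1$. If $Q$ has an upper $2\times2$ block $\Id+P$ and a lower block $P'$, the quadratic part of $\log f$ at $P=P'=0$ is $-\tr(P^2)+\tr(P'^tP')$. So again $\rho=n$ and $dk=2(\rho-2)$. Since $n>28\geq\dim\mathcal H_4(\AAA)$, this form is not $\Det\circ\iota$ for any $\AAA$ and any linear map $\iota:V\to\mathcal H_4(\AAA)$.
\end{Example}

\begin{Example}\rm
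The rank $\rho$ cannot be replaced by $n$, even if the dual variety is smooth. Let $f=g(\ell_1\times\ell_2)$ be the resultant of two linear forms $\ell_1,\ell_2$ and a form $g$ of degree $m$ in three variables (compare \cite{GRS}). Its dual is the smooth fourfold $\pp(\mathcal O(1)^{\oplus2}\oplus\mathcal O(m))$ over $\pp^2$. Here $d=2m+1$, $k=4$ and $n=6+\binom{m+2}2$. For $m\geq4$ one has $dk<2(n-2)$, although $d-1$ does not divide $k$. For $m\geq9$ even the inequality $2n\leq d(k+2)$ fails.
\end{Example}

\begin{Remark}\rm
The forms with $dk=2(\rho-2)$ are not classified here. They include the quadrics and the first two examples above. In this case Proposition~\ref{reiss} no longer guarantees a plane $\Pi$, so a different method is needed.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, {\em Geometry of Algebraic Curves, Vol. I}, Springer, 1985.

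\bibitem{CuRaSi1} R. Cunha, Z. Ramos and A. Simis, Degenerations of the generic square matrix. Polar map and determinantal structure, arXiv:1610.07681.

\bibitem{CuRaSi2} R. Cunha, Z. Ramos and A. Simis, Symmetry preserving degenerations of the generic symmetric matrix, arXiv:1802.08067.

\bibitem{FuLiu} B. Fu and J. Liu, Normalized tangent bundle, varieties with small codegree and pseudoeffective threshold, arXiv:2206.03770.

\bibitem{GKZ} I. M. Gelfand, M. M. Kapranov and A. V. Zelevinsky, {\em Discriminants, Resultants, and Multidimensional Determinants}, Birkh\"auser, 1994.

\bibitem{GRS} R. Gondim, F. Russo and G. Staglian\`o, Hypersurfaces with vanishing hessian via Dual Cayley Trick, J. Pure Appl. Algebra {\bf 224} (2020), 1215--1240.

\bibitem{GH} P. Griffiths and J. Harris, {\em Principles of Algebraic Geometry}, Wiley, 1978.

\bibitem{Han} K. Han, Classification of secant defective manifolds near the extremal case, Proc. Amer. Math. Soc. {\bf 142} (2014).

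\bibitem{Jacobson} N. Jacobson, {\em Structure and Representations of Jordan Algebras}, Amer. Math. Soc., 1968.

\bibitem{Landsberg} J. M. Landsberg, On degenerate secant and tangential varieties and local differential geometry, Duke Math. J. {\bf 85} (1996), 605--634.

\bibitem{LMR} J. M. Landsberg, L. Manivel and N. Ressayre, Hypersurfaces with degenerate duals and the Geometric Complexity Theory Program, Comment. Math. Helv. {\bf 88} (2013), 469--484.

\bibitem{MSS} R. Mu\~noz, J. C. Sierra and L. E. Sol\'a Conde, Tangential projections and secant defective varieties, Bull. London Math. Soc. {\bf 39} (2007).

\bibitem{Russo} F. Russo, {\em Tangents and Secants of Algebraic Varieties: Notes of a Course}, IMPA, 2003.

\bibitem{Segre} B. Segre, Bertini forms and Hessian matrices, J. London Math. Soc. {\bf 26} (1951), 164--176.

\bibitem{SV} T. A. Springer and F. D. Veldkamp, {\em Octonions, Jordan Algebras and Exceptional Groups}, Springer, 2000.

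\bibitem{Zak1} F. L. Zak, {\em Tangents and Secants of Algebraic Varieties}, Transl. Math. Monogr. {\bf 127}, Amer. Math. Soc., 1993.

\bibitem{Zak2} F. L. Zak, Determinants of projective varieties and their degrees, in {\em Algebraic Transformation Groups and Algebraic Varieties}, Encyclopaedia Math. Sci. {\bf 132}, Springer, 2004, 207--238.

\end{thebibliography}

\end{document}
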